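\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\kg}{\mathfrak{g}}
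\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Bw}{{\textstyle\bigwedge}}

\title{A topological index theorem on finite-volume locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a real semisimple Lie group with a compact Cartan subgroup, $K<G$ maximal compact, and $\Gamma<G$ a neat, irreducible lattice. We express the $L^2$-index of a Dirac operator on $\Gamma\backslash G/K$ as a finite linear combination of signatures of intersection forms on the cohomology of $\Gamma$. The coefficients are explicit and independent of $\Gamma$, and the real and rational ranks are arbitrary. The formula holds for all sufficiently regular parameters, and for all regular ones if $\Gamma$ is a congruence subgroup. It computes the multiplicities of individual discrete series representations in $L^2(\Gamma\backslash G)$ topologically, and identifies the contribution of the cusps with signature defects, in the spirit of Hirzebruch's conjecture on Hilbert modular varieties. We also prove a version for Hecke operators.
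\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected, real semisimple Lie group, $K<G$ a maximal compact subgroup, and $\Gamma<G$ a torsion-free lattice. The locally symmetric space $X=\Gamma\backslash G/K$ has finite volume, but in basic examples, such as Hilbert and Siegel modular varieties, it is not compact. If $G$ has a compact Cartan subgroup, then $X$ carries a family of Dirac operators $D_\mu$, parametrised by weights $\mu$. For sufficiently regular $\mu$, the index of $D_\mu$ is, up to sign, the multiplicity of a discrete series representation in $L^2(\Gamma\backslash G)$. Dimensions of spaces of holomorphic cusp forms are special cases.

For compact $X$, the Atiyah--Singer theorem equates this index with a topological invariant. This recovers Langlands' formula \cite{Lan}: the multiplicity is the covolume times the formal degree. For $X$ of finite volume, the index was defined by Moscovici \cite{Mos}, and computed in real rank $1$ by Barbasch and Moscovici \cite{BM}. Guo, Hochs and Wang \cite{GHW} lifted it to the $K$-theory of a Schwartz algebra on $G$, and showed that the terms in the rank $1$ formula come from traces on that algebra. Song \cite{Song} added Hecke operators in this setting.

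In higher rank, there are index theorems for signature operators \cite{Mul,Ste1,Ste2}. The sum of the multiplicities over an $L$-packet is an Euler characteristic, computed in \cite{Art89,GKM}. For a single member of a packet, one has Riemann--Roch on toroidal compactifications in the Hermitian case \cite{Mum}, Wakatsuki's formula for Siegel cusp forms in terms of Shintani zeta values \cite{Wak}, and Peng's formula for congruence subgroups in terms of endoscopic groups \cite{Peng}. None of these expresses the index of a general $D_\mu$ in terms of the topology of $X$. The model for such a result is Hirzebruch's conjecture \cite{Hir}, proved in \cite{ADS,Mul}: on Hilbert modular varieties, the $L$-values contributed by the cusps are signature defects.

The purpose of this paper is to supply this topological side of the index theorem, in all ranks. Let $\sign(X;V_\lambda)$ be the signature of the intersection form on the middle cohomology of $X$, with coefficients in the finite-dimensional representation $V_\lambda$ of $G$ with infinitesimal character $\lambda$. For neat $\Gamma$, we prove that
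\begin{equation}\label{eq intro}
\ind(D_{w\lambda})=\det(w)\sum_\nu a_\nu\,\chi_w(\lambda+\nu)\,\sign(X;V_{\lambda+\nu}).
\end{equation}
Here $w$ is a Weyl group element, the sum is finite, and the numbers $a_\nu\in\Z[1/2]$ and signs $\chi_w$ are explicit and depend only on $G$. The right hand side can be found by linear algebra from a triangulation of the Borel--Serre compactification. We obtain
\begin{itemize}
\item the equality \eqref{eq intro} for every neat, irreducible lattice, arithmetic or not, if $\lambda$ is sufficiently regular (Theorem \ref{thm general});
\item the same equality for all regular $\lambda$, if $\Gamma$ is a congruence subgroup (Theorem \ref{thm congr});
\item a topological formula for traces of Hecke operators on a single discrete series representation (Theorem \ref{thm Hecke}).
\end{itemize}
In particular, the contribution of the cusps to the index is always a combination of signature defects (Corollary \ref{cor defect}).

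A single signature cannot tell the members of a packet apart, but the signatures in all weights together can. The proof of \eqref{eq intro} consists of showing that
\begin{enumerate}
\item $\sign(X;V_\lambda)$ is the sum over $w$ of the multiplicities in the packet, weighted by the signs $\chi_w(\lambda)$;
\item these signs are pairwise \emph{distinct} characters of the weight lattice;
\item each multiplicity is a polynomial in $\lambda$.
\end{enumerate}
Fourier analysis modulo $2$ then isolates the terms. For Theorem \ref{thm general}, we prove the third point by index theory, without a trace formula or Eisenstein series. For the other two theorems, we also use computations by Arthur \cite{Art89}.

Several ingredients are borrowed. Signatures with flat, indefinite coefficients go back to Lusztig \cite{Lus} and Meyer \cite{Mey}. That such coefficients suffice to detect characteristic numbers of \emph{closed} manifolds coming from $K$ is an idea of Lusztig, developed by Gromov \cite[Section 8]{Gro}. In the Hermitian case, the first point above is a form of the Hodge index theorem. Our spectral gap estimate follows \cite{Par,AS}, and playing a gap off against Lipschitz bundle isomorphisms is in the style of Vafa and Witten \cite{VW}. The $p$-adic continuity of Hecke traces in the weight is familiar from the theory of eigenvarieties \cite{Urb}. To our knowledge, the three theorems are new.

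We do not treat singular parameters, for which $D_\mu$ need not be Fredholm, or lattices that are not neat. We also do not evaluate the signatures in closed form.

\section{Analytic and topological invariants}

\subsection{Notation}

Let $G$ be a real form, without compact factors, of a simply connected, complex semisimple group. Let $\kg=\kk\oplus\kp$ be the Cartan decomposition for $K$. We assume that a maximal torus $T<K$ is a Cartan subgroup of $G$; otherwise all indices vanish \cite{BM}. Write $\dim(G/K)=2q$.

Fix a positive root system $R^+=R_c^+\sqcup R_n^+$ for $(G,T)$, split into compact and noncompact roots, with half sums $\rho$, $\rho_c$ and $\rho_n$. Put $r:=\#R^+$. The character lattice $\Lambda$ of $T$ has a basis of fundamental weights $\varpi_1,\dots,\varpi_\ell$. We write
\[
\Lambda^{(n)}:=\{n_1\varpi_1+\dots+n_\ell\varpi_\ell\in\Lambda;\ n_i\ge n\text{ for all }i\}.
\]
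So $\Lambda^{(1)}$ is the set of regular dominant weights. Let $W$ be the Weyl group of the full root system, and $W_K$ that of $K$. The set $W^1:=\{w\in W;\ R_c^+\subset wR^+\}$ represents the cosets in $W_K\backslash W$. The discrete series consists of the representations $\pi_{w\lambda}$ with Harish-Chandra parameters $w\lambda$, for $w\in W^1$ and $\lambda\in\Lambda^{(1)}$.

Throughout, $\Gamma<G$ is an irreducible lattice that is \emph{neat}, in the weak sense that an element of $\Gamma$ is unipotent as soon as a positive power of it is. Every lattice has a neat subgroup of finite index. By Margulis' theorem, $\Gamma$ is arithmetic unless $G$ has real rank $1$. In both cases, $X=\Gamma\backslash G/K$ is the interior of a compact manifold with boundary. We write $m(\pi)$ for the multiplicity of $\pi$ in $L^2(\Gamma\backslash G)$. Complex conjugation shows that $m(\pi)=m(\pi^*)$.

\subsection{The $L^2$-index}

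Let $S=S^+\oplus S^-$ be the spinor module of $\kp$, a representation of a double cover $\widetilde K$ of $K$. It is graded so that $\rho_n$ is a weight of $S^+$. Let $U_\mu$ be the irreducible representation of $\widetilde K$ with highest weight $\mu-\rho_c$. If $\mu\in\Lambda$ is strictly dominant for $R_c^+$, then $S\otimes U_\mu$ descends to $K$, and we have the Dirac operator
\[
D_\mu:=\sum_j R(X_j)\otimes c(X_j)\otimes1\qquad\text{on }\bigl(L^2(\Gamma\backslash G)\otimes S\otimes U_\mu\bigr)^K.
\]
Here $\{X_j\}$ is an orthonormal basis of $\kp$, $R$ is the right regular representation and $c$ is the Clifford action. This operator is essentially self-adjoint. With $\Omega$ the Casimir element, Parthasarathy's formula \cite{Par} reads
\begin{equation}\label{eq Par}
D_\mu^2=-R(\Omega)+\|\mu\|^2-\|\rho\|^2.
\end{equation}

More generally, let $E=E^+\oplus E^-$ be a graded representation of $K$, and $D$ an odd, symmetric, $G$-invariant, first-order elliptic operator on $G\times_KE$. By \cite[Section 2]{Mos}, the $L^2$-kernel of $D$ on $X$ is finite-dimensional and lies in the discrete spectrum. Its graded dimension is $\ind(D)$. Since $D$ is an odd, self-adjoint operator on each of the finite-dimensional spaces $(\pi\otimes E)^K$, we have
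\begin{equation}\label{eq index sum}
\ind(D)=\sum_{\pi\in\hat G}m(\pi)\bigl(\dim(\pi\otimes E^+)^K-\dim(\pi\otimes E^-)^K\bigr),
\end{equation}
with finitely many nonzero terms. So $\ind(D)$ depends only on the class of $E$ in the representation ring $R(K)$, and does so additively.

For $D=D_{w\lambda}$, the bracket in \eqref{eq index sum} vanishes unless $\pi^*$ has infinitesimal character $\lambda$. On the discrete series, it equals $\det(w)$ for $\pi^*=\pi_{w\lambda}$, and zero otherwise \cite{AS}. If $\lambda\in\Lambda^{(2)}$, then every irreducible unitary representation with infinitesimal character $\lambda$ belongs to the discrete series, by the main result of \cite{SR}. Hence
\begin{equation}\label{eq mult}
\ind(D_{w\lambda})=\det(w)\,m(\pi_{w\lambda})\qquad\text{for }w\in W^1,\ \lambda\in\Lambda^{(2)}.
\end{equation}

\subsection{Twisted signatures}\label{sec sign}

Choose $\theta\in T$ such that $\Ad(\theta)$ is the Cartan involution. For $\beta$ in the root lattice, put $\varepsilon(\beta):=e^\beta(\theta)$. This is the homomorphism that is $1$ on compact roots and $-1$ on noncompact roots.

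For $\lambda\in\Lambda^{(1)}$, let $V_\lambda$ be the irreducible representation of $G$ with highest weight $\lambda-\rho$. Let $\epsilon_\lambda$ be the involution of $V_\lambda$ that acts on the weight space with weight $\lambda-\rho-\beta$ as $\varepsilon(\beta)$, and let $V_\lambda^\pm$ be its eigenspaces. Fix an inner product $(\cdot,\cdot)$ on $V_\lambda$ invariant under the compact real form $\kk\oplus i\kp$. As $\epsilon_\lambda$ commutes with $\kk$ and anticommutes with $\kp$, the Hermitian form $\langle v,v'\rangle:=(\epsilon_\lambda v,v')$ is $G$-invariant. So $V_\lambda$ defines a local system on $X$ with a flat, nondegenerate Hermitian form.

Let $\tau$ be the involution of $\Bw\kp_\C^*$ equal to $i^{j(j-1)+q}*$ in degree $j$, with eigenspaces $\Bw^\pm$. We orient $G/K$ so that
\begin{equation}\label{eq orient}
\Bw^+-\Bw^-=(S^+-S^-)\otimes(S^++S^-)\quad\text{in }R(K).
\end{equation}
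(The other orientation gives the opposite sign.) Let $H_!^q(X;V_\lambda)$ be the image of $H^q_c(X;V_\lambda)$ in $H^q(X;V_\lambda)$. By Poincar\'e duality,
\[
B(\alpha,\beta):=i^{q^2}\int_X\langle\alpha\wedge\beta\rangle
\]
is a nondegenerate Hermitian form on this space.

\begin{definition}
The \emph{twisted signature} $\sign(X;V_\lambda)$ is the signature of $B$.
\end{definition}

It is determined by the oriented proper homotopy type of $X$ and the Hermitian local system.

\subsection{Hecke operators}

We call $\Gamma$ a \emph{congruence subgroup} if $G=\bG(\R)$ for a simply connected $\Q$-group $\bG<\SL_d$, and $\Gamma=\bG(\Q)\cap K_f$ for a compact open subgroup $K_f<\bG(\mathbb A_f)$. Then every $g\in\bG(\Q)$ defines a Hecke operator
\[
(T_g\varphi)(x)=\sum_{\gamma\in\Gamma\backslash\Gamma g\Gamma}\varphi(\gamma x)
\]
on $L^2(\Gamma\backslash G)$. It commutes with $G$, and has adjoint $T_{g^{-1}}$. We write $\ind(g,D)$ for its graded trace on $\ker(D)$. This is given by \eqref{eq index sum}, with $m(\pi)$ replaced by the trace of $T_g$ on $\Hom_G(\pi,L^2(\Gamma\backslash G))$.

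Hecke operators also act on $H^q_!(X;V_\lambda)$. Suppose that this space is the $B$-orthogonal sum of Hecke-invariant subspaces $H^+$ and $H^-$ on which $B$ is positive and negative definite, respectively. Lemma \ref{lem harmonic} implies that this is the case if $\lambda\in\Lambda^{(2)}$. We then set
\[
\sign(g,X;V_\lambda):=\tr(T_g|H^+)-\tr(T_g|H^-).
\]
The summands of any other such decomposition project isomorphically and equivariantly onto $H^\pm$. So this number depends only on $B$ and the Hecke action on cohomology.

\section{Index theorems}

\subsection{The coefficients}

For $w\in W^1$, consider the homomorphism
\[
\chi_w\colon\Lambda\to\{\pm1\},\qquad\chi_w(\nu):=\varepsilon(w\nu-\nu).
\]

\begin{lemma}\label{lem distinct}
The characters $\chi_w$, for $w\in W^1$, are pairwise distinct.
\end{lemma}

\begin{proposition}\label{prop sign}
For all $\lambda\in\Lambda^{(2)}$,
\[
\sign(X;V_\lambda)=\sum_{w\in W^1}\det(w)\chi_w(\lambda)\ind(D_{w\lambda}).
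\]
If $\Gamma$ is a congruence subgroup and $g\in\bG(\Q)$, the same relation holds between $\sign(g,X;V_\lambda)$ and the numbers $\ind(g,D_{w\lambda})$.
\end{proposition}

These two results are proved in Subsection \ref{sec pf sign}. The index theorems invert this relation. To state them, put $y:=z(1+z)/2$ and define
\begin{equation}\label{eq a}
a(z)=\sum_na_nz^n:=y^{r+1}\sum_{j=0}^r\binom{r+j}{j}(1-y)^j.
\end{equation}
For $\nu=n_1\varpi_1+\dots+n_\ell\varpi_\ell$, we write $a_\nu:=a_{n_1}\cdots a_{n_\ell}\in\Z[1/2]$. This is zero unless $r+1\le n_i\le4r+2$ for all $i$.

\subsection{Index theorems: general lattices and congruence subgroups}

\begin{theorem}[Index theorem, general lattices]\label{thm general}
There is an $n_0$ such that for all $w\in W^1$ and $\lambda\in\Lambda^{(n_0)}$,
\begin{equation}\label{eq main}
\ind(D_{w\lambda})=\det(w)\sum_{\nu\in\Lambda}a_\nu\,\chi_w(\lambda+\nu)\,\sign(X;V_{\lambda+\nu}).
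\end{equation}
If $\Gamma$ is arithmetic and not cocompact, then $n_0$ depends only on $G$.
\end{theorem}

\begin{theorem}[Index theorem, congruence subgroups]\label{thm congr}
If $\Gamma$ is a congruence subgroup, then \eqref{eq main} holds for all $w\in W^1$ and $\lambda\in\Lambda^{(1)}$, so for all regular parameters.
\end{theorem}

By \eqref{eq mult}, the sum in \eqref{eq main} is the multiplicity of $\pi_{w\lambda}$ if, in addition, $\lambda\in\Lambda^{(2)}$.

Let $d(\lambda)$ be the common formal degree of the representations $\pi_{w\lambda}$. It is a polynomial of degree $r$. The integral over $X$ of the local index form of $D_{w\lambda}$ is $\det(w)\vol(\Gamma\backslash G)d(\lambda)$; see \cite{AS}. By \eqref{eq GKRS twisted} below, the \emph{signature defect}
\[
\dft(X;V_\lambda):=\sign(X;V_\lambda)-\vol(\Gamma\backslash G)\,d(\lambda)\sum_{w\in W^1}\chi_w(\lambda)
\]
is therefore the difference between the twisted signature and the Chern--Weil integral that would compute it if $X$ were compact.

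\begin{corollary}\label{cor defect}
Under the hypotheses of Theorem \ref{thm general} or Theorem \ref{thm congr},
\[
\det(w)\ind(D_{w\lambda})=\vol(\Gamma\backslash G)\,d(\lambda)+\sum_{\nu\in\Lambda}a_\nu\,\chi_w(\lambda+\nu)\dft(X;V_{\lambda+\nu}).
\]
\end{corollary}

In real rank $1$, the first term on the right is the contribution of the semisimple elements of $\Gamma$ to the index theorems in \cite{BM,GHW}. So the corollary gives a topological meaning to the total of the non-semisimple contributions there.

\begin{example}
Let $G=\Sp(4,\R)$, with compact positive root $(1,-1)$. For $\lambda=(a,b)\in\Lambda^{(2)}$, Proposition \ref{prop sign} states that
\begin{multline*}
\sign(X;V_{(a,b)})=m(\pi_{(a,b)})+(-1)^bm(\pi_{(a,-b)})\\+(-1)^am(\pi_{(b,-a)})+(-1)^{a+b}m(\pi_{(-b,-a)}).
\end{multline*}
This agrees with the Hodge index theorem. All four characters of $\Lambda/2\Lambda$ occur, and \eqref{eq main} recovers each of the four Hodge numbers from signatures.
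\end{example}

\begin{example}
Let $\Gamma<\Sp(2n,\R)$ be a neat congruence subgroup of the split $\Q$-form, let $k>n+1$, and put $\lambda=(k-1,\dots,k-n)$. Then $\ind(D_\lambda)$ is the dimension of the space $S_k(\Gamma)$ of Siegel cusp forms; see \cite{Wak}. So
\[
\dim S_k(\Gamma)=\sum_\nu a_\nu\sign(X;V_{\lambda+\nu}).
\]
Theorem 1.1 in \cite{Wak} writes this dimension as $\sum_{j=0}^n\zeta_jC_j(k)$. The $C_j$ are rational polynomials of distinct degrees, independent of $\Gamma$. The term with $j=0$ is the volume term, and for $j\geq1$ the number $\zeta_j$ is a Shintani zeta value at $j-n$, multiplied by a ratio of indices. By Corollary \ref{cor defect}, each $\zeta_j$ with $j\ge1$ is a rational linear combination of signature defects, with coefficients independent of $\Gamma$. This is an analogue of Hirzebruch's conjecture for Siegel modular varieties.
\end{example}

\subsection{Index theorem for Hecke operators}

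Let $p$ be an odd prime. We view $\overline\Q$ as a subfield of $\C$, and fix an embedding $\overline\Q\hookrightarrow\overline\Q_p$. Let $F:=\{\sum_in_i\varpi_i;\ n_i\in\{1,2\}\}$, a set of representatives of $\Lambda/2\Lambda$.

\begin{theorem}[Index theorem, Hecke operators]\label{thm Hecke}
Let $\Gamma$ be a congruence subgroup and $g\in\bG(\Q)$. Suppose that $g$ and the $p$-components of all elements of $K_f$ lie in $1+pM_d(\Z_p)$. Then for all $w\in W^1$ and $\lambda\in\Lambda^{(1)}$,
\[
\ind(g,D_{w\lambda})=\frac{\det(w)}{2^\ell}\lim_{n\to\infty}\sum_{\nu\in F}\chi_w(\lambda+\nu)\,\sign(g,X;V_{\lambda+p^n\nu}).
\]
All terms are algebraic numbers, and the limit is $p$-adic.
\end{theorem}

Theorems \ref{thm general}, \ref{thm congr} and \ref{thm Hecke} and Corollary \ref{cor defect} are proved in Subsection \ref{sec pf thms}.

\section{Signatures as indices}

\subsection{Harmonic forms}

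We identify the $V_\lambda$-valued $L^2$-forms on $X$ with
\[
\bigl(L^2(\Gamma\backslash G)\otimes\Bw\kp_\C^*\otimes V_\lambda\bigr)^K,
\]
using the positive definite inner product on $V_\lambda$. The involution $\hat\tau:=\tau\otimes\epsilon_\lambda$ satisfies $d^*=-\hat\tau d\hat\tau$, so it anticommutes with $d+d^*$. On forms of degree $q$,
\begin{equation}\label{eq B tau}
B(\alpha,\beta)=(\hat\tau\alpha,\beta)_{L^2}.
\end{equation}
Let $\cH_\lambda$ be the $L^2$-kernel of $d+d^*$, and write $\cM_\mu:=\Hom_G(\pi_\mu^*,L^2(\Gamma\backslash G))$. The following fact is well known.

\begin{lemma}\label{lem harmonic}
Let $\lambda\in\Lambda^{(2)}$. Then $\cH_\lambda$ is concentrated in degree $q$, and
\[
\bigoplus_{w\in W^1}\cM_{w\lambda}\cong\cH_\lambda\cong H^q_!(X;V_\lambda).
\]
Both isomorphisms commute with Hecke operators, and the second preserves $B$.
\end{lemma}

\begin{proof}
A representation $\pi$ contributes the space
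\[
\Hom_G(\pi,L^2(\Gamma\backslash G))\otimes H^*(\kg,K;\pi\otimes V_\lambda)
\]
to $\cH_\lambda$. If this is nonzero, then $\pi^*$ has infinitesimal character $\lambda$, so $\pi=\pi_{w\lambda}^*$ for some $w$. For these representations, the $(\kg,K)$-cohomology is one-dimensional and lies in degree $q$; see \cite[Section II.5]{BW}. This gives the first isomorphism.

Tempered representations in the discrete spectrum are cuspidal \cite{Wal}. So the elements of $\cH_\lambda$ decrease rapidly. The complex of rapidly decreasing forms computes $H_c^*(X;V_\lambda)$, compatibly with integration; see \cite[Section 5]{Bor}. (These two results rest on reduction theory, which is provided by \cite{GR} for nonarithmetic lattices.) Taking cohomology classes therefore defines a Hecke-equivariant map $\cH_\lambda\to H^q_!(X;V_\lambda)$ preserving $B$. It is injective, because $B$ is nondegenerate on $\cH_\lambda$ by \eqref{eq B tau}.

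Let $\alpha$ be a closed, compactly supported $q$-form. Then $\alpha=\alpha_0+\alpha_1$, where $\alpha_0\in\cH_\lambda$ and $\alpha_1$ is an $L^2$-limit of differentials of compactly supported forms. The smooth, closed form $\alpha_1$ pairs to zero with every closed, compactly supported form. So it is exact by Poincar\'e duality, and the map is surjective.
\end{proof}

\subsection{Signs attached to discrete series representations}\label{sec pf sign}

\begin{proof}[Proof of Lemma \ref{lem distinct}]
We have $\chi_w(\nu)=e^\nu(w^{-1}\cdot\theta)/e^\nu(\theta)$. So $\chi_w=\chi_v$ if and only if $vw^{-1}$ fixes $\theta$. The complexification of $G$ is simply connected. By Steinberg's theorem \cite{Stb}, the stabiliser of $\theta$ in $W$ is then generated by the reflections in the roots $\alpha$ with $e^\alpha(\theta)=1$. So it equals $W_K$. For $v,w\in W^1$, the condition $vw^{-1}\in W_K$ means that $v=w$.
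\end{proof}

\begin{proof}[Proof of Proposition \ref{prop sign}]
The character of $S^+-S^-$ is $e^{\rho_n}\prod_{\alpha\in R_n^+}(1-e^{-\alpha})$. So Weyl's character formulas for $V_\lambda$ and $U_{w\lambda}$ give the identity (see \cite{GKRS})
\begin{equation}\label{eq GKRS}
(S^+-S^-)\otimes V_\lambda=\sum_{w\in W^1}\det(w)\,U_{w\lambda}.
\end{equation}
Every weight that occurs here has the form $\lambda-\rho_c+\beta$, with $\beta$ in the root lattice. Multiply the coefficient of this weight by $\varepsilon(\beta)$. On the left, this turns $S^+-S^-$ into $S^++S^-$, and $V_\lambda$ into $V_\lambda^+-V_\lambda^-$. The weights of $U_{w\lambda}$ differ from $w\lambda-\rho_c$ by sums of compact roots, so $U_{w\lambda}$ is multiplied by $\varepsilon(w\lambda-\lambda)=\chi_w(\lambda)$. After tensoring with $S^+-S^-$ and using \eqref{eq orient}, we obtain
\begin{equation}\label{eq GKRS twisted}
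(\Bw^+-\Bw^-)\otimes(V_\lambda^+-V_\lambda^-)=\sum_{w\in W^1}\det(w)\chi_w(\lambda)\,(S^+-S^-)\otimes U_{w\lambda}.
\end{equation}

The left hand side is the class in $R(K)$ of $\Bw\kp_\C^*\otimes V_\lambda$, graded by $\hat\tau$. By \eqref{eq index sum}, the index of $d+d^*$ for this grading equals $\sum_w\det(w)\chi_w(\lambda)\ind(D_{w\lambda})$. By \eqref{eq B tau} and Lemma \ref{lem harmonic}, it also equals $\sign(X;V_\lambda)$.

The eigenspaces of $\hat\tau$ in $\cH_\lambda$ are Hecke-invariant, so they can be used as $H^\pm$. The same argument then applies to traces of $T_g$.
\end{proof}

\section{Dependence on the parameter}

The main step in this section is the following.

\begin{proposition}\label{prop poly}
There are an integer $n_0\ge2$ and polynomials $P_w$ of degree at most $r$, for $w\in W^1$, such that
\[
\det(w)\ind(D_{w\lambda})=P_w(\lambda)\qquad\text{for all }\lambda\in\Lambda^{(n_0)}.
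\]
If $\Gamma$ is arithmetic and not cocompact, then $n_0$ depends only on $G$.
\end{proposition}

On a compact manifold, this holds because virtual bundles of rank zero are nilpotent in $K$-theory. On $X$, an isomorphism of twisting bundles need not preserve the $L^2$-index. It does so if its derivative is small compared to a spectral gap of the operator. We show that the gap grows with $\lambda$, while the nilpotence can be implemented by fixed isomorphisms with bounded derivatives.

We use the standard decomposition rule
\begin{equation}\label{eq tensor}
E\otimes U_\mu=\bigoplus_\nu U_{\mu+\nu}.
\end{equation}
Here $\nu$ runs over the weights of a representation $E$ of $\widetilde K$, with multiplicities, and $\mu$ is far enough from the compact walls in terms of $E$.

\subsection{A spectral gap}

\begin{lemma}\label{lem gap}
There is a $c>0$, depending only on $G$, such that for all $n\geq1/c$, $\lambda\in\Lambda^{(n)}$ and $w\in W^1$, the spectrum of $D_{w\lambda}^2$ lies in $\{0\}\cup[cn,\infty)$.
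\end{lemma}

\begin{proof}
Write $\mu=w\lambda$ and $\delta=w\rho-\rho_c$. The weights of $S$ are the elements $\delta-\beta$, where $\beta$ is the sum of a set $A$ of noncompact roots in $wR^+$. The two halves of $S$ correspond to the parities of $\#A$. Let $S'$ be the half where $\#A$ is odd.

Let $n$ be large. By \eqref{eq tensor}, each irreducible constituent of $S'\otimes U_\mu$ is of the form $Z=U_{\mu+\delta-\beta}$, with $A$ nonempty. The same rule shows that $Z$ occurs in $S\otimes U_{\mu-\beta}$. We apply \eqref{eq Par} to $\mu$ and to $\mu-\beta$. On $(L^2(\Gamma\backslash G)\otimes Z)^K$, this gives
\[
D_\mu^2=D_{\mu-\beta}^2+\|\mu\|^2-\|\mu-\beta\|^2\ \ge\ 2(\mu,\beta)-\|\beta\|^2.
\]
There are finitely many $\beta$, and each is a nonempty sum of roots in $wR^+$. So the right hand side is at least $cn$, for small enough $c$ and $n\geq 1/c$. Hence $D_\mu^2\ge cn$ on the half corresponding to $S'$. The nonzero spectra of $D_\mu^2$ on the two halves coincide, and the claim follows.
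\end{proof}

Since its kernel is finite-dimensional, the operator $D_{w\lambda}$ in this lemma is Fredholm.

\subsection{Bundle isomorphisms with bounded derivatives}

Let $G=NAK$ be an Iwasawa decomposition.

\begin{lemma}\label{lem unip}
There is an $\eta>0$ such that for all $x\in G/K$, the group $\Gamma_x$ generated by $\{\gamma\in\Gamma;\ d(x,\gamma x)<\eta\}$ lies in a conjugate of $N$. If $\Gamma$ is arithmetic and not cocompact, then $\eta$ depends only on $G$.
\end{lemma}

\begin{proof}
If $\Gamma$ is cocompact, then $\Gamma_x$ is trivial for small $\eta$. Suppose that it is not cocompact, and let $d(x,\gamma x)<\eta$. We claim that $\gamma$ is unipotent if $\eta$ is small.

If $\Gamma$ is arithmetic, then $\Ad(\Gamma)$ preserves a lattice in $\kg$. The characteristic polynomial of $\Ad(\gamma)$ is then monic and integral, of degree $\dim(G)$, and its roots have absolute values $e^{O(\eta)}$. For $\eta\leq1$, there are only finitely many such polynomials. So for $\eta$ small in terms of $G$, all roots lie on the unit circle. By Kronecker's theorem, they are roots of unity, and a power of $\gamma$ is unipotent.

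If $G$ has real rank $1$, then the lengths of closed geodesics in $X$ have a positive lower bound. So for small $\eta$, the element $\gamma$ is trivial or parabolic, and again a power of it is unipotent \cite{GR}. In both cases, the claim follows from neatness.

By the Margulis lemma, $\Gamma_x$ is virtually nilpotent if $\eta$ is small in terms of $G$. Its Zariski closure is generated by unipotent elements, so it is connected, and hence nilpotent. The unipotent elements of a connected, nilpotent algebraic group form a closed subgroup. So $\Gamma_x$ is a unipotent group, and is conjugate to a subgroup of $N$.
\end{proof}

Every unitary representation $E$ of $K$ defines a Hermitian vector bundle $\mathcal E=(\Gamma\backslash G)\times_KE\to X$, with the connection $\nabla$ induced by the Cartan decomposition.

\begin{lemma}\label{lem iso}
There is an integer $k$, depending only on $G$ and $\eta$, with the following property. Let $E_1,\dots,E_k$ be graded unitary representations of $K$, with $\dim E_i^+=\dim E_i^-$. Let $E=E^+\oplus E^-$ be their graded tensor product. Then there is a unitary, locally Lipschitz isomorphism $u\colon\mathcal E^+\to\mathcal E^-$ with $\|\nabla u\|_\infty\le L$, where $L$ depends only on $G$, $\eta$ and the $E_i$.
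\end{lemma}

\begin{proof}
Put $s=\eta/4$, and let $Y\subset X$ be a maximal $s$-separated set. By the Bishop--Gromov inequality, every ball of radius $4s$ in $X$ contains at most $k$ points of $Y$, where $k$ depends only on $G$ and $s$. (This uses a lower bound on the Ricci curvature, but none on the injectivity radius.) So $Y$ can be partitioned into $4s$-separated sets $Y_1,\dots,Y_k$. The open set $O_i:=\{x;\ d(x,Y_i)<2s\}$ is a disjoint union of balls. Define
\[
\psi_i:=\max\bigl(0,2s-d(\cdot,Y_i)\bigr),\qquad\phi_i:=\psi_i\Bigl(\sum_j\psi_j^2\Bigr)^{-1/2}.
\]
Maximality of $Y$ implies that $\sum_j\psi_j^2\ge s^2$. So the functions $\phi_i$ have Lipschitz constants bounded in terms of $k$ and $s$. They vanish outside $O_i$, and $\sum_i\phi_i^2=1$.

Consider a ball in $O_i$, and a lift $x\in G/K$ of its centre. If two points of $B(x,2s)$ are related by $\gamma\in\Gamma$, then $\gamma\in\Gamma_x$. So the ball can be identified with an open subset of $\Gamma_x\backslash G/K$. By Lemma \ref{lem unip}, we have $\Gamma_x\subset hNh^{-1}$ for some $h\in G$. The section $hnaK\mapsto hna$ of $G\to G/K$ is equivariant under $hNAh^{-1}$. So it defines a unitary trivialisation of $\mathcal E_i^\pm$ over $\Gamma_x\backslash G/K$. The group $hNAh^{-1}$ acts transitively on $G/K$, and $G$ preserves $\nabla$. Hence the connection form in this trivialisation has constant norm, independent of $h$.

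A fixed unitary isomorphism of vector spaces $E_i^+\cong E_i^-$ now yields a unitary isomorphism $u_i\colon\mathcal E_i^+\to\mathcal E_i^-$ over $O_i$, with $\nabla u_i$ bounded in terms of $E_i$. Let $\hat u_i$ be the odd, self-adjoint involution $u_i+u_i^*$, acting on the $i$th factor of the graded tensor product. These operators anticommute where they are both defined. So
\[
\Phi:=\sum_{i=1}^k\phi_i\hat u_i
\]
is an odd, self-adjoint endomorphism of $\mathcal E$ over all of $X$, with $\Phi^2=\sum_i\phi_i^2=1$. Its covariant derivative is bounded as required, and we take $u:=\Phi|_{\mathcal E^+}$.
\end{proof}

\subsection{Difference equations}

We view $R(K)$ as the ring of $W_K$-invariants in $\Z[\Lambda]$.

\begin{lemma}\label{lem diff}
Let $\xi=\sum_\nu\xi_\nu e^\nu\in R(K)$ be a product of $k$ virtual representations of dimension zero. There is an $n$, depending only on $G$, $\eta$ and these virtual representations, such that for all $w\in W^1$ and $\lambda\in\Lambda^{(n)}$,
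\[
\sum_\nu\xi_\nu\ind(D_{w\lambda+\nu})=0.
\]
\end{lemma}

\begin{proof}
Write $\xi=E^+-E^-$, with $E$ as in Lemma \ref{lem iso}. Let $D$ and $D'$ be the Dirac operators twisted by $U_{w\lambda}\otimes E^+$ and $U_{w\lambda}\otimes E^-$, respectively. For large $n$, the rule \eqref{eq tensor} writes them as direct sums of operators $D_{w\lambda+\nu}$. So the claim is that $\ind(D)=\ind(D')$.

By Lemma \ref{lem gap}, both operators are Fredholm, and the nonzero spectrum of $|D|$ is bounded below by a number $b(n)$ that tends to infinity with $n$. The isomorphism $u$ of Lemma \ref{lem iso} identifies the domains of $D$ and $D'$, and
\[
u^*D'u-D=\sum_jc(X_j)\otimes1\otimes u^*\nabla_{X_j}u.
\]
This is an odd operator of norm at most $2qL$, independently of $\lambda$. A bounded perturbation whose norm is less than the reduced minimum modulus of a Fredholm operator does not change its index \cite[Theorem IV.5.22]{Kato}. We apply this to the part of $D$ from even to odd sections, with $n$ so large that $b(n)>2qL$.
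\end{proof}

\begin{proof}[Proof of Proposition \ref{prop poly}]
Let $J\subset\C[\Lambda]$ be the ideal generated by the elements $\xi$ in Lemma \ref{lem diff}. It is generated by finitely many of them. The ring $R(K)$ separates the $W_K$-orbits in the complexification of $T$, so the zero set of $J$ consists of the identity element. By the Nullstellensatz, there is an $m$ such that $J$ contains all products
\[
(e^{w\varpi_{i_1}}-1)\cdots(e^{w\varpi_{i_m}}-1),\qquad w\in W^1.
\]
Write each of these finitely many products as a combination of the generators, with coefficients in $\C[\Lambda]$. Lemma \ref{lem diff} then gives an $n_0\geq 2$, depending only on $G$ and $\eta$, such that all $m$-fold forward differences of $\lambda\mapsto\ind(D_{w\lambda})$ in the directions $\varpi_i$ vanish on $\Lambda^{(n_0)}$. This set is a translate of $\Z_{\ge0}^\ell$. By Newton's interpolation formula, $\det(w)\ind(D_{w\lambda})$ is a polynomial $P_w(\lambda)$ on it.

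The manifold $X$ has the homotopy type of a finite complex. So by \eqref{eq mult} and Lemma \ref{lem harmonic}, there is a $C>0$ such that for all $\lambda\in\Lambda^{(n_0)}$,
\[
0\le P_w(\lambda)=m(\pi_{w\lambda})\le\dim H^q(X;V_\lambda)\le C\dim V_\lambda.
\]
By Weyl's dimension formula, the right hand side has degree $r$ in $\lambda$. Hence $\deg P_w\le r$.
\end{proof}

\subsection{Parameters near the walls}

For congruence subgroups, we need the following qualitative consequence of \cite{Art89}. It does not require any knowledge of the global coefficients in the trace formula.

\begin{proposition}\label{prop Arthur}
Let $\Gamma$ be a congruence subgroup, $g\in\bG(\Q)$ and $w\in W^1$. There are a finite set $\Xi$ of homomorphisms $\Lambda\to\overline\Q^\times$ and complex polynomials $Q_\xi$, such that
\[
\ind(g,D_{w\lambda})=\sum_{\xi\in\Xi}\xi(\lambda)Q_\xi(\lambda)\qquad\text{for all }\lambda\in\Lambda^{(1)}.
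\]
Under the hypothesis of Theorem \ref{thm Hecke}, the set $\Xi$ can be chosen so that all values $\xi(\lambda)$ are principal units in $\overline\Q_p$.
\end{proposition}

\begin{proof}
By strong approximation, $\Gamma\backslash G=\bG(\Q)\backslash\bG(\mathbb A)/K_f$. The operator $T_g$ is the action of a multiple $h$ of the characteristic function of $K_fg^{-1}K_f$. Let $f_\lambda\in C_c^\infty(G)$ be a pseudo-coefficient of $\pi_{w\lambda}^*$. By \cite{Lab}, $\tr\pi(f_\lambda)$ is $\det(w)$ times the bracket in \eqref{eq index sum} for $D_{w\lambda}$. The function $f_\lambda$ is cuspidal, and its traces are supported on a single, regular infinitesimal character. These properties are all that is used in the following three steps from \cite{Art89}. (They are applied to a single discrete series representation in \cite{Wak} as well.)
\begin{enumerate}
\item By \cite[Section 3]{Art89}, the invariant trace formula \cite{Art88} becomes
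\begin{equation}\label{eq trace formula}
\det(w)\ind(g,D_{w\lambda})=\sum_M\frac{|W_0^M|}{|W_0^{\bG}|}\sum_\gamma a^M(\Sigma,\gamma)\,h_M(\gamma)\,I_M(\gamma,f_\lambda).
\end{equation}
The sums are finite. They run over the rational Levi subgroups $M$ containing a fixed minimal one, and over classes $\gamma$ in $M(\Q)$. The set $\Sigma$ is any large enough finite set of places. The factor $a^M(\Sigma,\gamma)h_M(\gamma)$ does not involve $f_\lambda$. It vanishes unless, at each finite place, $\gamma$ has the characteristic polynomial of an element of the support of $h$.

\item Let $A_M$ be the $\Q$-split centre of $M$, and let $t\in M(\R)$ be regular in $G$. By \cite[Section 4]{Art89}, $I_M(t,f_\lambda)=0$ unless $t$ is elliptic in $M(\R)$ modulo $A_M$. In the elliptic case, it equals $|D^G(t)|^{1/2}\Theta_{w\lambda}(t)$, up to a constant independent of $t$ and $\lambda$. Here $D^G$ is the Weyl discriminant, and $\Theta_{w\lambda}$ is the character of $\pi_{w\lambda}$.

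\item Let $\gamma\in M(\R)$ have semisimple part $\sigma$. By \cite[Section 5 and Appendix]{Art89}, $I_M(\gamma,f_\lambda)$ is a finite linear combination of limits
\[
\lim_{b\to1}\,\lim_{t\to1}\,\partial_t\,I_M(b\sigma t,f_\lambda).
\]
Here $b$ runs over a generic ray in $A_M(\R)$, $t$ runs over a chamber in a Cartan subgroup of the centraliser of $\sigma$ in $M(\R)$, and $\partial_t$ is a constant-coefficient differential operator of order at most $r$. These data are independent of $\lambda$.
\end{enumerate}

On each connected component of the regular set in a Cartan subgroup, Harish-Chandra's character formula has the form
\[
|D^G(t)|^{1/2}\Theta_{w\lambda}(t)=\sum_{v\in W}c_v\,e^{v\lambda}(t),
\]
where the complexified Cartan subgroup is identified with that of $T$. The constants $c_v$ are the same for all $\lambda\in\Lambda^{(1)}$; see \cite{GKM}. So steps 2 and 3 show that
\begin{equation}\label{eq IM}
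I_M(\gamma,f_\lambda)=\sum_{v\in W}e^{v\lambda}(\sigma)\,Q_{M,\gamma,v}(\lambda)\qquad\text{for }\lambda\in\Lambda^{(1)},
\end{equation}
with polynomials $Q_{M,\gamma,v}$ of degree at most $r$. This is zero unless $\sigma$ is elliptic in $M(\R)$ modulo $A_M$.

Consider the classes $\gamma$ that contribute to \eqref{eq trace formula}. By step 1, the eigenvalues of $\gamma^{\pm1}$ have denominators bounded in terms of $h$. So each rational character of $M$ takes finitely many values on these classes. By ellipticity, these values determine the complex absolute values of the eigenvalues. Hence only finitely many characteristic polynomials occur, for all $\lambda$ and $\Sigma$ together. The homomorphisms $\nu\mapsto e^{v\nu}(\sigma)$ therefore form a finite set $\Xi$.

On any finite subset of $\Lambda^{(1)}$, we may use a single set $\Sigma$. By \eqref{eq trace formula} and \eqref{eq IM}, the function $\lambda\mapsto\ind(g,D_{w\lambda})$ agrees on that subset with an element of the span of the functions $\xi Q$, for $\xi\in\Xi$ and $\deg Q\le r$. This span is finite-dimensional, so the function itself belongs to it.

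Under the hypothesis of Theorem \ref{thm Hecke}, step 1 at the place $p$ shows that the eigenvalues of $\sigma$ are principal units in $\overline\Q_p$. The weights of the faithful representation $\bG\to\SL_d$ generate $\Lambda$. So every $\xi(\lambda)$ is a product of integer powers of such eigenvalues.
\end{proof}

\subsection{Proofs of the index theorems}\label{sec pf thms}

\begin{lemma}\label{lem separate}
Let $Q_v$, for $v\in W^1$, be polynomials on $\Lambda$ of degree at most $r$, and put $s:=\sum_v\chi_vQ_v$. Then for all $w\in W^1$ and $\lambda\in\Lambda$,
\[
Q_w(\lambda)=\sum_\nu a_\nu\,\chi_w(\lambda+\nu)\,s(\lambda+\nu).
\]
\end{lemma}

\begin{proof}
The sum in \eqref{eq a} is the Taylor polynomial of $y^{-r-1}$ of order $r$ at $y=1$. So $a(z)-1$ is divisible by $(z-1)^{r+1}$. Also, $a(z)$ is divisible by $(z+1)^{r+1}$.

Let $\mathsf t_i$ be translation of functions on $\Lambda$ by $\varpi_i$. The right hand side of the claim is the value at $\lambda$ of
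\[
a(\mathsf t_1)\cdots a(\mathsf t_\ell)\Bigl(Q_w+\sum_{v\ne w}\chi_w\chi_vQ_v\Bigr).
\]
Each $a(\mathsf t_i)$ fixes $Q_w$, because $(\mathsf t_i-1)^{r+1}Q_w=0$. If $v\ne w$, then Lemma \ref{lem distinct} gives an $i$ with $(\chi_w\chi_v)(\varpi_i)=-1$. For this $i$,
\[
(\mathsf t_i+1)^{r+1}(\chi_w\chi_vQ_v)=\chi_w\chi_v\,(1-\mathsf t_i)^{r+1}Q_v=0.
\]
So $a(\mathsf t_i)$ annihilates the term for $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm general}]
By Propositions \ref{prop sign} and \ref{prop poly},
\begin{equation}\label{eq sign poly}
\sign(X;V_\lambda)=\sum_{v\in W^1}\chi_v(\lambda)P_v(\lambda)
\end{equation}
for $\lambda\in\Lambda^{(n_0)}$. If $a_\nu\ne0$, then $\lambda+\nu$ also lies in this set. So by Lemma \ref{lem separate}, the sum in \eqref{eq main} equals $P_w(\lambda)=\det(w)\ind(D_{w\lambda})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm congr}]
By Proposition \ref{prop Arthur} with $g=e$, the function $\det(w)\ind(D_{w\lambda})-P_w(\lambda)$ is an exponential polynomial on $\Lambda^{(1)}$. It vanishes on $\Lambda^{(n_0)}$. Monomials times distinct characters are linearly independent on any translate of $\Z_{\ge0}^\ell$, so this function vanishes on all of $\Lambda^{(1)}$.

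By Proposition \ref{prop sign}, the equality \eqref{eq sign poly} then holds on $\Lambda^{(2)}$. If $\lambda\in\Lambda^{(1)}$ and $a_\nu\ne0$, then $\lambda+\nu\in\Lambda^{(2)}$. So Lemma \ref{lem separate} applies as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor defect}]
Apply Lemma \ref{lem separate} with $Q_v=\vol(\Gamma\backslash G)\,d$ for all $v$, and subtract the result from $\det(w)$ times \eqref{eq main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Hecke}]
Write $J_v(\lambda):=\det(v)\ind(g,D_{v\lambda})$. For $\lambda\in\Lambda^{(2)}$, this is the trace of $T_g$ on $\cM_{v\lambda}$. By Lemma \ref{lem harmonic}, it is a sum of eigenvalues of $T_g$ on $H^q(X;V_\lambda)$. These are algebraic, because the representation $V_\lambda$ of $\bG(\Q)$ is defined over $\overline\Q$.

The products of elements of $\Xi$ with monomials take algebraic values, and are linearly independent on $\Lambda^{(2)}$. So the polynomials $Q_\xi$ in Proposition \ref{prop Arthur} have algebraic coefficients. In particular, $J_v(\lambda)$ is algebraic for all $\lambda\in\Lambda^{(1)}$.

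Let $\lambda\in\Lambda^{(1)}$ and $\nu\in F$. As $n\to\infty$, we have $\xi(\nu)^{p^n}\to1$ and $Q_\xi(\lambda+p^n\nu)\to Q_\xi(\lambda)$ in $\overline\Q_p$. Hence $J_v(\lambda+p^n\nu)\to J_v(\lambda)$. Furthermore, $\lambda+p^n\nu\in\Lambda^{(2)}$, and $\chi_v(p^n\nu)=\chi_v(\nu)$ because $p$ is odd. So Proposition \ref{prop sign} implies that
\[
\lim_{n\to\infty}\sign(g,X;V_{\lambda+p^n\nu})=\sum_{v\in W^1}\chi_v(\lambda+\nu)J_v(\lambda).
\]
Multiply by $\chi_w(\lambda+\nu)$, and average over $\nu\in F$. By Lemma \ref{lem distinct} and orthogonality of the characters of $\Lambda/2\Lambda$, the result is $J_w(\lambda)$.
\end{proof}

\end{document}
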